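\documentclass{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{res}{Corollary}
\newtheorem{rem}{Remark}
\newtheorem{ex}{Example}

\newcommand{\eps}{\varepsilon}
\renewcommand{\P}{\mathsf P}
\newcommand{\E}{\mathsf E}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\K}{\mathcal K}
\newcommand{\A}{\mathcal A}
\newcommand{\G}{\mathcal G}
\newcommand{\df}{\mathrm d}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\begin{document}

\title[The far dissipation range of the Navier--Stokes equations]
{Jump amplitude calculus and the far dissipation range of randomly
forced Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Navier--Stokes equations on the two- or three-dimensional torus
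are considered, driven in finitely many Fourier modes by a Wiener
process or by a locally stable L\'evy process. It is proved that, at
almost every time of existence of the strong solution, the energy
carried by the wave numbers above $K$ is at least $e^{-CK}$ for all
large $K$. Thus the exponential form of the classical upper bound is
sharp, and the solution has singularities in the complex domain. The
proof is based on differentiation along the amplitudes of the noise.
\end{abstract}

\maketitle

\section{Introduction}

We study the Navier--Stokes equation
\be\label{eq1}
\df u=\Big(\nu\Delta u-\tfrac12 b(u,u)\Big)\df t+\df Z_t
\ee
on the torus $\T^d$, $d\in\{2,3\}$. Here $\nu>0$ is arbitrary,
$\frac12b(u,u)$ is the Leray projection of $(u\cdot\nabla)u$, and
$Z$ is a L\'evy process, possibly a Wiener one, which acts on finitely
many Fourier modes. Our question is how fast the Fourier coefficients
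of the solution decay.

Kraichnan \cite{Kr} predicted that far in the dissipation range the
decay is exponential in the wave number $K$. Other classical models
give $\exp(-cK^2)$ \cite{Town} or $\exp(-cK^{4/3})$ \cite{Pao}.
Frisch and Morf \cite{FM} related the exponential law to singularities
of the analytic continuation of the solution. For numerical evidence
see \cite{Chen}. The subject is discussed further in \cite{BFPRT},
where it is shown that solutions become entire if the Laplacian is
replaced by an exponentially strong dissipation.

One half of the prediction is a theorem. Strong solutions are analytic
in space, so the decay is at least exponential; see \cite{FT},
\cite{DT} and, for random forces, \cite{BKL}, \cite{Mat}. The other
half asserts that the decay is not faster than exponential, and to our
knowledge it has remained open in both dimensions. The closest results
we know are the following. For $d=2$ and a degenerate Wiener noise,
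finite-dimensional projections of the solution have densities
\cite{MP}, so that no Fourier coefficient vanishes; no rate in the
wave number is obtained. Li and Sinai \cite{LS} constructed special
complex-valued solutions on $\R^3$ which blow up. Finally, for the
Burgers equation the complex singularities can be read off from the
Cole--Hopf formula.

In this paper we prove the exponential lower bound for (\ref{eq1}),
for every initial condition and every viscosity. For $d=2$ four
Brownian motions suffice, as in the ergodic theorem of \cite{HM}.
The method shares one principle with the Malliavin calculus for jump processes
\cite{Bis}, \cite{BGJ}, in the form used by Ivanenko and Kulik
\cite{IK}. One differentiates the solution along the jump amplitudes,
and a lower bound for the derivative prevents the law from
concentrating. We apply this principle to Fourier coefficients of
higher and higher order, on shorter and shorter time intervals.

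Our statements hold at almost every time, and at every fixed time for
stationary planar solutions. We do not determine how the decay rate
depends on $\nu$. The proof needs a noise which is active on
arbitrarily short intervals, so unforced flows and compound Poisson
forces are not covered.

\section{Notation, assumptions, and main results}

\subsection{Notation and assumptions}

Let $\T^d=\R^d/(2\pi\Z)^d$ and $e_k(x)=e^{ik\cdot x}$. All vector
fields are divergence free with zero mean; that is,
$u=\sum_{k\ne0}\hat u_ke_k$ with $\hat u_k\in\C^d$ and
$k\cdot\hat u_k=0$. The dot product is bilinear, and $|\cdot|$ is the
Hermitian norm. With $\Pi_ka=a-k(k\cdot a)/(k\cdot k)$, the symmetric
bilinear map $b$ is given by
\be\label{b}
b(ae_j,a'e_l)=i\beta_{j,l}(a,a')e_{j+l},\qquad
\beta_{j,l}(a,a')=\Pi_{j+l}\big[(a\cdot l)a'+(a'\cdot j)a\big],
\ee
where $\beta_{j,l}=0$ if $j+l=0$. For $\rho>0$ let $\G_\rho$ be the
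space of complex fields with
$$
\|u\|_\rho=\sum_ke^{\rho|k|}|\hat u_k|<\infty.
$$
The \emph{radius of analyticity}
$$
\rad(u)=\liminf_{|k|\to\infty}\frac{-\log|\hat u_k|}{|k|}
$$
is the largest $r$ such that $u$ extends holomorphically to
$\{|\mathrm{Im}\,x|<r\}$.

Let $\K=-\K$ be a finite subset of $\Z^d\setminus\{0\}$, and let $E$
be the space of real fields with spectrum in $\K$. We fix a basis
$f_1,\dots,f_{d_0}$ of $E$ and identify $E$ with $\R^{d_0}$. Let $Z$
be a L\'evy process in $E$ with Gaussian covariance $\Sigma$, L\'evy
measure $\mu$, and arbitrary drift. We assume the following.

\textbf{H.} (i) If $d=3$, then $\K$ spans $\R^3$. If $d=2$, then $\K$
contains two vectors of different lengths which are neither collinear
nor orthogonal.

(ii) Either $\Sigma$ is non-degenerate, in which case we put
$\alpha=2$; or $\Sigma=0$ and there are $\alpha\in(0,2)$ and
$c_0,C_0,x_0>0$ such that
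$$
\mu(\{|z|>\eps\})\le C_0\eps^{-\alpha},\quad \eps\in(0,1],
$$
and, for every unit vector $e$, the image of $\mu$ under
$z\mapsto e\cdot z$ dominates $c_0|x|^{-1-\alpha}\df x$ on $(0,x_0)$
or on $(-x_0,0)$.

Condition (i) holds for $\K=\{\pm(1,0),\pm(1,1)\}$ and for the six
unit vectors of $\Z^3$. Condition (ii) holds for a standard Wiener
process. It also holds for stable and tempered stable processes,
either rotationally invariant or with independent components of a
common index. No moments of $Z$ are required.

Equation (\ref{eq1}) is solved path by path, as an equation for $u-Z$.
For a real $u(0)\in H^1$ there is a unique strong solution, with
$u-Z\in C([0,\zeta),H^1)$, on a maximal interval $[0,\zeta)$. If
$d=2$, then $\zeta=\infty$, and data from $L_2$ enter $H^1$ at once.
The initial value is always independent of $Z$.

Below, $C$ and $c$ are positive constants whose values may change.
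They may depend on $\nu$, $\K$, the law of $Z$, and the numbers
$\rho,R$ in bounds of the form $\|u\|_\rho\le R$. The phrase ``for
large $n$'' refers to the same data.

\subsection{Main results: formulation}

The first theorem is local in time. It is uniform in the initial
value, which may be $0$.

\begin{thm}\label{thm1}
Let \textbf{H} hold and $\rho,R>0$. For every large $n$ there is a
random variable $T_n\in(0,3\exp(-n^{30})]$, independent of $Z$, with
the following property. For every non-random real $u(0)$ with
$\|u(0)\|_\rho\le R$, with probability at least $1-e^{-cn}$ one has
$T_n<\zeta$ and
\be\label{local}
\max_{|k|\ge K}|\hat u_k(T_n)|\ge\exp(-n^{32}K)
\quad\hbox{for all sufficiently large }K.
\ee
\end{thm}

The second theorem gives the exponential law.

\begin{thm}\label{thm2}
Let \textbf{H} hold.

I. Let $u(0)\in H^1$. With probability one, for Lebesgue almost every
$t\in(0,\zeta)$ there are random $0<c(t)<C(t)<\infty$ such that
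\be\label{main}
e^{-C(t)K}\le\sum_{|k|\ge K}|\hat u_k(t)|^2\le e^{-c(t)K}
\quad\hbox{for all sufficiently large }K.
\ee
In particular, $0<\rad(u(t))<\infty$.

II. Let $d=3$, and let $u$ be a jointly measurable $L_2$-valued
process on $[0,\infty)$, adapted to a filtration for which $Z$ is a
L\'evy process. Suppose that for almost every $s$, with probability
one, $u(s)\in H^1$ and $u$ agrees with the strong solution issued from
$u(s)$ at time $s$ as long as the latter exists. Then, with
probability one, (\ref{main}) holds for almost every $t>0$.
\end{thm}

\begin{rem}
The hypothesis of statement II is the weak--strong uniqueness property
of Leray type solutions. Thus the result does not depend on whether
three-dimensional solutions blow up.
\end{rem}

\begin{res}\label{cor}
Let $d=2$, let \textbf{H} hold, and let $\pi$ be an invariant
probability measure of (\ref{eq1}). Then $\pi$-almost every field
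satisfies (\ref{main}). Moreover, for some non-random $C_1$,
$$
\int\sum_{|k|\ge K}|\hat u_k|^2\,\pi(\df u)\ge e^{-C_1K}
\quad\hbox{for all sufficiently large }K.
$$
\end{res}

In particular, no law $\exp(-cK^\gamma)$ with $\gamma>1$ can describe
these stationary states. For their existence and uniqueness see
\cite{HM} in the Wiener case and \cite{PZZ} for a class of jump
noises.

\subsection{Main results: discussion}

The difficulty is that the nonlinearity may vanish.

\begin{ex}
Let $d=2$, and let $\K$ lie on a line through the origin or on a
circle centered at the origin. Then $b=0$ on $E\times E$, and the
solution started from rest is a trigonometric polynomial at all times;
cf.\ \cite{HM}. Hence some condition like \textbf{H} (i) is necessary.
\end{ex}

To obtain an exponential lower bound, one would like a coefficient of
size $A$ at a frequency $k$ to produce a coefficient of size roughly
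$A^2$ near $2k$. But a plane wave does not interact with itself, and
the interactions of neighboring waves may cancel. We do not try to
bound $b(u,u)$ from below. Instead we differentiate along the
amplitude of a jump. A jump bends the wave fronts, and a bent wave
does interact with itself. Lemma \ref{lem_packet} shows that the
corresponding derivative is bounded below on every wave packet.

This lemma plays the part of the lower bound for the stochastic
derivative in \cite{IK}. There, one integration by parts turns the
lower bound into a formula for the density. Here the derivative is
exponentially small and the step is repeated infinitely often, so the
relative losses in the exponent have to be summable. Estimates of
Norris type \cite{Nor} lose a fixed power at each bracket.
Proposition \ref{prop_main} follows their pattern of removing one
derivative at a time, but has a much smaller loss.

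Two other ingredients have classical sources. The wave packet is
extracted by a form of the Wiman--Valiron method of the maximal term
\cite{Hay}, and the comparison of quadratic with linear terms at the
maximum is in the spirit of Clunie's lemma \cite{Clu}. The chains of
brackets in Lemma \ref{lem_start} are of the kind used in \cite{EM},
\cite{Rom}, \cite{HM}.

\section{Derivatives along the jump amplitudes}\label{s3}

If $\alpha<1$, we subtract from $Z$ a linear function $\gamma t$,
$\gamma\in E$, so that $Z$ becomes the sum of its jumps. Otherwise we
put $\gamma=0$. Then (\ref{eq1}) reads $\df u=F(u)\df t+\df Z_t$ with
$$
F(u)=\nu\Delta u-\tfrac12b(u,u)+\gamma.
$$
Throughout this section $n$ is a large integer, and
\be\label{range}
L=L_n=n^{40},\qquad \exp(-2n^{30})\le h\le\exp(-n^{30}).
\ee
The numerical exponents are chosen for convenience only.

\subsection{Perturbations of the noise}

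\begin{lem}\label{lem_noise}
1. $\P\big(\sup_{t\le h}|Z_t|>e^{n/4}h^{1/\alpha}\big)\le e^{-cn}$.

2. Let $\tau$ be uniform on $[0,h]$ and independent of $Z$. If
$a_0,a_1\in\R$ and $a_2\in\R^{d_0}$ satisfy
$\max(h|a_1|,h^{1/\alpha}|a_2|)\ge1$, then
$$
\P\big(|a_0+a_1\tau+a_2\cdot Z_\tau|\le e^{-n/4}\big)\le e^{-cn}.
$$
\end{lem}

\begin{proof}
1. Let $0<r\le1$, and let $\gamma_r$ be the drift of $Z$ with respect
to truncation at level $r$. Removing the jumps larger than $r$ and
applying Doob's inequality gives Pruitt's bound \cite{Pru}:
$$
\P\Big(\sup_{t\le h}|Z_t|>r\Big)\le Ch\left[\mu(\{|z|>r\})+
\frac1{r^2}\Big(\mathrm{tr}\,\Sigma+\int_{|z|\le r}|z|^2\mu(\df z)\Big)
+\frac{|\gamma_r|}r\right].
$$
By \textbf{H} (ii) and the choice of $\gamma$, the bracket is at most
$Cr^{-\alpha}\log(e/r)$. The logarithm is needed for $\alpha=1$ only.
Hence
\be\label{pruitt}
\P\Big(\sup_{t\le h}|Z_t|>xh^{1/\alpha}\Big)\le Cn^{30}x^{-\alpha},
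\qquad 1\le x\le e^n,
\ee
which proves statement 1.

2. Put $\eps=e^{-n/4}$. Suppose first that
$h^{1/\alpha}|a_2|<\eps^{1/2}$. Then $h|a_1|\ge1$, and by
(\ref{pruitt}) we have $|a_2\cdot Z_\tau|\le\eps^{1/4}$ outside an
event of probability $e^{-cn}$. It remains to note that
$\P(|a_0+a_1\tau|\le2\eps^{1/4})\le4\eps^{1/4}$.

In the opposite case put $e=a_2/|a_2|$ and
$r=\eps^{1/2}h^{1/\alpha}$. Since
$\P(\tau<\eps^{\alpha/8}h)=\eps^{\alpha/8}$, it is enough to bound
$\P(|e\cdot Z_t-a|\le r)$ for fixed $a\in\R$ and
$t\ge\eps^{\alpha/8}h$. If $\alpha=2$, the Gaussian component gives
the bound $Crt^{-1/2}\le C\eps^{3/8}$.

Let $\alpha<2$. Put $s=\eps^{1/4}h^{1/\alpha}$, and fix a $C^1$
probability density $\varphi$ supported by $[1,2]$. After a change of
sign if necessary, the L\'evy measure of $e\cdot Z$ dominates
$cs^{-\alpha}s^{-1}\varphi(x/s)\df x$. Let $\Omega_1$ be the event
that the corresponding compound Poisson component jumps before time
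$t$. On this event $e\cdot Z_t=U+s\xi$, where $s\xi$ is the amplitude
of its first jump, and $\xi$ has density $\varphi$ and is independent
of $(U,\Omega_1)$. Integration by parts in this amplitude gives, for
$\theta\in C^1_b(\R)$,
$$
\E\big[\theta'(e\cdot Z_t);\Omega_1\big]=
-\frac1s\,\E\Big[\int\theta(U+sx)\varphi'(x)\df x;\Omega_1\Big].
$$
Take an increasing $\theta$ with $\theta'\ge1$ on $[a-r,a+r]$ and
$|\theta|\le2r$. Then
$$
\P(|e\cdot Z_t-a|\le r)\le Cr/s+\exp(-cts^{-\alpha})\le
C\eps^{1/4}+\exp(-c\eps^{-\alpha/8}).\qedhere
$$
\end{proof}

\subsection{Differential properties of the solution}

The norm $\|\cdot\|_\rho$ is submultiplicative, and
$|\beta_{j,l}(a,a')|\le2|j+l||a||a'|$ when $a\cdot j=a'\cdot l=0$.
Hence $\|e^{\nu t\Delta}b(u,v)\|_\rho\le
Ct^{-1/2}\|u\|_\rho\|v\|_\rho$. The contraction principle for the mild
equation gives $t_0=t_0(\rho,R)>0$ such that, for $t\le t_0$,
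\be\label{ball}
\|u(0)\|_\rho\le R,\ \ \sup_{s\le t}|Z_s|\le1\quad\Longrightarrow\quad
t<\zeta,\ \ \sup_{s\le t}\|u(s)-Z_s\|_\rho\le R+1.
\ee
By Pruitt's bound, the condition on $Z$ fails with probability at most
$Ct$.

By a \emph{polynomial} we mean a $\C^d$-valued polynomial map which is
continuous on every $\G_\rho$. For a vector field $V$ we write
$X_VG(u)=G'(u)V(u)$, and we put
$$
X_0=X_F,\qquad X_i=X_{f_i},\quad i=1,\dots,d_0.
$$
Thus $X_i$, $i\ge1$, is the derivative with respect to the amplitude
of a jump in the direction $f_i$. For $f$ in the complexification of
$E$, the operator $X_f$ is a linear combination of these derivatives.
We have
\be\label{bracket}
[X_V,X_W]=X_{W'V-V'W},\qquad [X_f,X_0]=X_{\nu\Delta f-b(f,\cdot)}.
\ee
For a word $I=(i_1,\dots,i_l)$ in the letters $0,\dots,d_0$ put
$|I|=l$ and $X_I=X_{i_1}\cdots X_{i_l}$. The letter $0$ has
\emph{degree} $1$, the other letters have degree $1/\alpha$, and
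$\deg I$ is the sum of the degrees. Every letter has degree at least
$1/2$. We write $g_p(u)=\hat u_p$.

\begin{lem}\label{lem_apriori}
If $\|u\|_\rho\le R$ and $|I|=l\ge1$, then
$|X_Ig_p(u)|\le C(Cl^3)^l$ for every $p$.
\end{lem}

\begin{proof}
For $j=0,\dots,l$ let $B_j$ be the closed ball of radius $R+1-j/l$ in
$\G_{\rho_j}$, where $\rho_j=\frac\rho2(1+j/l)$. For $u\in B_{j+1}$
the norms $\|F(u)\|_{\rho_j}$ and $\|f_i\|_{\rho_j}$ are at most
$Cl^2$. The Cauchy inequality on a complex line through $u$ gives
$\sup_{B_{j+1}}|X_iG|\le Cl^3\sup_{B_j}|G|$. Since $|g_p|\le R+1$ on
$B_0$, the claim follows.
\end{proof}

Fix $p$, write $g=g_p$, and put
$$
q_h(I)=e^{n|I|}h^{\deg I},\qquad
\Psi_h(u)=\max_{|I|\le n^{11}}q_h(I)|X_Ig(u)|.
$$
The empty word is included. The weight $q_h$ is multiplicative under
concatenation. By Lemma \ref{lem_apriori}, for $\|u\|_\rho\le R$ and
$|I|\le n^{11}+3$ we have
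$q_h(I)|X_Ig(u)|\le C\exp(-n^{30}|I|/3)$. In particular,
\be\label{long}
q_h(I)|X_Ig(u)|\le Ce^{-4L},\qquad 12n^{10}\le|I|\le n^{11}+3.
\ee

\begin{lem}\label{lem_step}
Let $\|u(0)\|_\rho\le R$, $\Psi:=\Psi_h(u(0))\ge e^{-3L}$, and
$\sup_{t\le h}|Z_t|\le e^{n/4}h^{1/\alpha}$. Then for $t\le h$ and
$|I|\le n^{11}$
\be\label{first}
q_h(I)\big|X_Ig(u(t))-X_Ig(u(0))\big|\le Ce^{-3n/4}\Psi,
\ee
and for $t\le h$ and $|I|<n^{11}$
\be\label{second}
q_h(I)\Big|X_Ig(u(t))-\Big(1+tX_0+\sum_{i\ge1}Z_t^iX_i\Big)X_Ig(u(0))
\Big|\le Ce^{-3n/2}\Psi.
\ee
\end{lem}

\begin{proof}
The function $v=u-Z$ is absolutely continuous in $\G_{\rho/2}$ and
solves $\dot v=F(v+Z)$. Since $F$ is quadratic, (\ref{bracket}) gives
for every polynomial $G$
$$
\frac{\df}{\df s}G(v(s))=\Big(X_0+\sum_iZ^i_s[X_i,X_0]+
\frac12\sum_{i,j}Z_s^iZ_s^j\big[X_i,[X_j,X_0]\big]\Big)G(v(s)).
$$
Join $u(0)$ to $u(t)$ by the path which follows $v(s)$, $s\le t$, and
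then the segment from $v(t)$ to $v(t)+Z_t$. By (\ref{ball}) this path
stays in a fixed ball of $\G_\rho$. Along it,
\be\label{path}
\df G=\sum_{1\le|J|\le3}X_JG\,\df\theta_J,\qquad
\int|\df\theta_J|\le Ce^{-3n|J|/4}q_h(J),
\ee
where the scalar functions $\theta_J$ do not depend on $G$. For the
one-letter words $0$ and $i\ge1$, their total increments are $t$ and
$Z_t^i$.

Let $\Psi^*<\infty$ be the supremum of $\Psi_h$ on the path. Apply
(\ref{path}) to $G=X_Ig$, and use (\ref{long}) for the words longer
than $n^{11}$. We find that $q_h(I)X_Ig$ varies along the path by at
most $Ce^{-3n/4}(\Psi^*+e^{-4L})$. Hence $\Psi^*\le2\Psi$, and
(\ref{first}) holds with $u(t)$ replaced by any point of the path.

Now apply (\ref{path}) again. After multiplication by $q_h(I)$, the
terms with $|J|\ge2$ contribute at most $Ce^{-3n/2}\Psi$. In the terms
with $|J|=1$ we replace $X_JX_Ig$ by its value at $u(0)$. By the bound
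just proved, the resulting error is also at most $Ce^{-3n/2}\Psi$.
This gives (\ref{second}).
\end{proof}

\subsection{Lower bounds}

Put $N=n^{11}$ and $h_{n,j}=\exp(-n^{30}-6nj)$, $j=0,\dots,N$. These
numbers lie in the range (\ref{range}). Let the variables
$\tau_{n,j}$, $j<N$, be uniform on $[0,h_{n,j}]$, independent of each
other for all $n$ and $j$, and independent of $Z$. Put
$$
\sigma_n=\sum_{j<N}\tau_{n,j}\le2\exp(-n^{30}).
$$
The next proposition turns a lower bound for a derivative of a Fourier
coefficient into a lower bound for the coefficient itself.

\begin{prop}\label{prop_main}
Let $\|u(0)\|_\rho\le R$. Suppose that for some $p$ and some word
$I_0$ with $|I_0|\le N$
$$
A:=\exp(-n^{30}\deg I_0)\,|X_{I_0}g_p(u(0))|\ge e^{-2L}.
$$
Then, with probability at least $1-e^{-cn}$,
$$
|\hat u_p(t)|\ge A\exp(-n^{30})\quad\hbox{for all }
t\in[\sigma_n,\sigma_n+h_{n,N}].
$$
\end{prop}

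\begin{proof}
Let $u_j$ be the solution at time $s_j=\sum_{l<j}\tau_{n,l}$. By
(\ref{ball}), outside an event of probability at most $e^{-n}$, all
the $u_j$ exist and lie in a fixed ball of $\G_\rho$. We use the
preceding lemmas for this ball. Put $\Psi^j=\Psi_{h_{n,j}}(u_j)$, and
let $I^j$ be a word attaining this maximum, chosen by a fixed rule.
Then $\Psi^0\ge A$.

Suppose that $u_j$ is in the ball and $\Psi^j\ge e^{-3L}$. By
(\ref{long}), $|I^j|<12n^{10}$, and so $\deg I^j\le Cn^{10}$. We claim
that, given the past up to $s_j$, with probability at least
$1-2e^{-cn}$
\be\label{claim}
\Psi^{j+1}\ge\exp(-Cn^{11})\Psi^j,\qquad
\deg I^{j+1}\le\max(\deg I^j-1/4,\,0).
\ee

Write $h=h_{n,j}$, $q=q_h$, $g=g_p$. By statement 1 of Lemma
\ref{lem_noise}, we may assume that Lemma \ref{lem_step} applies on
$[s_j,s_j+h]$. Then
\be\label{upper}
q(J)|X_Jg(u_{j+1})|\le2\Psi^j,\qquad |J|\le N.
\ee
Passing to the scale $h_{n,j+1}$ multiplies the weight of $J$ by
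$e^{-6n\deg J}$.

If $I^j$ is empty, then $|g(u_{j+1})|\ge\Psi^j/2$ by (\ref{first}).
At the new scale every other word contributes at most
$2e^{-3n}\Psi^j$. Hence (\ref{claim}) holds.

Otherwise $I^j=iI$ for a letter $i$ and a word $I$. Let $z$ be the
increment of $Z$ over $[s_j,s_{j+1}]$, and consider the vector
$$
\frac{e^nq(I)}{\Psi^j}\Big(1+\tau_{n,j}X_0+\sum_{l\ge1}z^lX_l\Big)
X_Ig(u_j)\in\C^d=\R^{2d}.
$$
Its component in the direction of $X_iX_Ig(u_j)$ has the form
$a_0+a_1\tau_{n,j}+a_2\cdot z$. Since
$q(i)q(I)|X_iX_Ig(u_j)|=\Psi^j$, the coefficients satisfy the
condition in statement 2 of Lemma \ref{lem_noise}. So, outside an
event of probability $e^{-cn}$, this vector has length at least
$e^{-n/4}$. Then (\ref{second}) gives
$$
q(I)|X_Ig(u_{j+1})|\ge\big(e^{-5n/4}-Ce^{-3n/2}\big)\Psi^j\ge
e^{-4n/3}\Psi^j.
$$
Therefore $\Psi^{j+1}\ge e^{-4n/3}e^{-6n\deg I}\Psi^j$, which is the
first part of (\ref{claim}). By (\ref{upper}), a word $J$ with
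$\deg J\ge\deg I+1/4$ contributes at most
$2e^{-3n/2}e^{-6n\deg I}\Psi^j$ at the new scale, and so it is not a
maximizer. As $\deg I\le\deg I^j-1/2$, the second part follows.

We sum the probabilities of the exceptional events over $j<N$. Outside
an event of probability $e^{-cn}$, induction on $j$ gives
$\Psi^j\ge A\exp(-Cn^{22})\ge e^{-3L}$ for all $j\le N$, together with
(\ref{claim}) at every step. Since $N>4\deg I^0$, the word $I^N$ is
empty. Thus $|g(u_N)|=\Psi^N$. One more application of statement 1 of
Lemma \ref{lem_noise} and of (\ref{first}), with $h=h_{n,N}$, shows
that $|g(u(t))|\ge\Psi^N/2$ on the required interval.
\end{proof}

\section{Proof of Theorem \ref{thm1}}

We first prove three deterministic lemmas, which supply the large
derivatives required in Proposition \ref{prop_main}. Put
$$
Q_f(u)=b\big(u,b(f,u)\big)-\tfrac12b\big(f,b(u,u)\big).
$$
By (\ref{bracket}), $[[X_f,X_0],X_0]$ is the derivative along the
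vector field
\be\label{double}
Q_f(u)-\nu\Delta b(f,u)-\nu b(u,\Delta f)+\nu b(f,\Delta u)
+\nu^2\Delta^2f+b(f,\gamma).
\ee
We call $f$ \emph{elementary} if $f=ze_m$, where $m\in\K$ and $z$ is a
real unit vector orthogonal to $m$. For such $f$,
\be\label{Qf}
Q_f(u)=-\frac12\sum_{j,l}S_m(j,l)(\hat u_j,\hat u_l)\,e_{j+l+m},
\ee
where, for $a\cdot j=a'\cdot l=0$,
\begin{multline*}
S_m(j,l)(a,a')=\beta_{j+m,l}\big(\beta_{m,j}(z,a),a'\big)+
\beta_{j,l+m}\big(a,\beta_{m,l}(z,a')\big)\\
-\beta_{m,j+l}\big(z,\beta_{j,l}(a,a')\big).
\end{multline*}
We extend $S_m(j,l)$ to $\C^d\times\C^d$ by composing it with
$(\Pi_j,\Pi_l)$. At integer points its norm is at most
$C(1+|j|)^2(1+|l|)^2$.

\begin{lem}\label{lem_packet}
There are $c,\delta>0$ with the following property. Let $k\in\Z^d$ and
$1\le w\le\delta|k|$. Let $W$ be a complex field with spectrum in
$\{j:|j-k|\le w\}$. Then, for some elementary $f$,
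$$
\sum_p\big|g_p(Q_f(W))\big|\ge c\sup_x|W(x)|^2.
$$
\end{lem}

\begin{proof}
By (\ref{Qf}), a translation of $W$ does not change the left hand
side. So we may assume that $|W(0)|=\sup|W|=1$. Fix an elementary
field $ze_m$, and put $s=S_m+S_{-m}$ and $\kappa=k/|k|$. Then
\be\label{at0}
Q_{ze_m}(W)(0)+Q_{ze_{-m}}(W)(0)=
-\frac12\sum_{j,l}s(j,l)(\hat W_j,\hat W_l).
\ee

The function $(j,l,t)\mapsto S_{tm}(j,l)$ is rational and homogeneous
of degree two. It is holomorphic and bounded in a complex neighborhood
of $(\kappa,\kappa,0)$, uniformly in the real unit vector $\kappa$. It
vanishes at $t=0$, because $\beta_{0,j}(z,a)=(z\cdot j)a$ when
$a\cdot j=0$. Its even part in $t$ therefore vanishes to second order.
By homogeneity, $\|s(j,l)\|\le C$ on a complex polydisc of radius
$c|k|$ about $(k,k)$.

Expand $s$ in its Taylor series at $(k,k)$. A coefficient of order $r$
has norm at most $C(c|k|)^{-r}$. Bernstein's inequality for the
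trigonometric polynomial $e_{-k}W$ gives
$$
\Big|\sum_j(j-k)^\eta\,\hat W_j\Big|\le w^{|\eta|}
$$
for every multi-index $\eta$. Consequently, with $a=\Pi_kW(0)$,
\be\label{freeze}
\sum_{j,l}s(j,l)(\hat W_j,\hat W_l)=s(k,k)(a,a)+O(\delta).
\ee
The same inequality gives
$k\cdot W(0)=\sum_j(k-j)\cdot\hat W_j=O(w)$, so $|a|=1+O(\delta)$.

Let us compute $s(k,k)(a,a)$. We have $\beta_{k,k}(a,a)=0$ and
$$
a_m:=\beta_{m,k}(z,a)=(z\cdot k)a+(a\cdot m)z',\qquad
z'=z-\frac{2(z\cdot k)}{|k+m|^2}(k+m).
$$
Since $a_m\cdot(k+m)=0$ and $a\cdot k=0$,
$$
\begin{aligned}
S_m(k,k)(a,a)&=2\Pi_{2k+m}\big[(a\cdot m)a_m-(a_m\cdot m)a\big]\\
&=2(a\cdot m)\,\Pi_{2k+m}\big[(a\cdot m)z'-(z'\cdot m)a\big].
\end{aligned}
$$
As $|k|\ge1/\delta$, it follows that $s(k,k)(a,a)=4\Theta+O(\delta)$,
where
\be\label{Theta}
\Theta=(a\cdot m)\big[(a\cdot m)\Pi_\kappa z+
2(z\cdot\kappa)(\kappa\cdot m)a\big].
\ee

For every real unit $\kappa$ and every non-zero $a\in\C^d$ with
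$a\cdot\kappa=0$, some elementary field gives $\Theta\ne0$. Indeed, if
$d=3$, take $m\in\K$ with $a\cdot m\ne0$. Then $\kappa\times m\ne0$,
and for $z$ parallel to $\kappa\times m$ we get
$\Theta=(a\cdot m)^2z$. If $d=2$, write $k^\perp=(-k_2,k_1)$. Then
$a=\lambda\kappa^\perp$ with $\lambda\ne0$, and $z=m^\perp/|m|$ gives
$$
\Theta=-\lambda^2|m|^{-1}(\kappa^\perp\cdot m)^2(\kappa\cdot m)
\kappa^\perp.
$$
This is non-zero for one of the two vectors from \textbf{H} (i).

By compactness, the maximum of $|\Theta|$ over the elementary fields
is at least $c|a|^2$. For small $\delta$ the statement now follows
from (\ref{at0}) and (\ref{freeze}).
\end{proof}

For a field $u$ put $\ell_k=-\log|\hat u_k|$ and
$$
M(u,y,n)=\max\big\{y|k|-\ell_k:\ \ell_k\le L_n\big\}.
$$
This is the logarithm of the maximal term of the Fourier series in a
tube of width $y$, when the coefficients below $e^{-L_n}$ are ignored.

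\begin{lem}\label{lem_double}
Let $\|u\|_\rho\le R$, let $n$ be large, and suppose that
$$
1\le y\le n^{31},\qquad M:=M(u,y,n)\ge n^{38}.
$$
Put $y'=y(1+2n^{-2})$. Then there are $p$ and a word $I$ with
$|I|\le3$ such that the number $\ell=-\log|X_Ig_p(u)|$ satisfies one
of the following:
\begin{itemize}
\item[(a)] $I$ is empty, $\ell\le L_n$, $y|p|\ge L_n/4$, and
$y'|p|-\ell\ge M+n^{38}/4$;
\item[(b)] $\ell\le3L_n/4$ and $y'|p|-\ell\ge7M/4$.
\end{itemize}
\end{lem}

\begin{proof}
Write $L=L_n$ and $\A=\{k:\ell_k\le L\}$. On $\A$ we have
$|k|\le2L/\rho$. Put
$$
\lambda=\frac{\rho y}{2n^{42}},\qquad \bar y=y(1+n^{-2}),\qquad
w=n^{22}y^{-1/2}.
$$
Let $k_*$ maximize $y|k|+\lambda|k|^2/2-\ell_k$ over $\A$, and put
$\ell_*=\ell_{k_*}$. Since $\lambda|k|\le yn^{-2}$ on $\A$,
\be\label{kstar}
\bar y|k_*|-\ell_*\ge M.
\ee
If $\ell_*>L/3$, then $y|k_*|\ge L/4$, and (a) holds with $p=k_*$.

Let $\ell_*\le L/3$. Since $\ell_*\ge-\log R$, (\ref{kstar}) gives
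$|k_*|\ge n^{38}/(3y)$. Hence
\be\label{sizes}
n^6\le w\le n^{22},\qquad w/|k_*|\le3n^{-1/2},\qquad
yw\le n^{75/2},\qquad \lambda w^2=\rho n^2/2.
\ee
Put $Y=(y/|k_*|+\lambda)k_*$, so that $|Y|\le2y$. By convexity,
$$
y|k|+\frac\lambda2|k|^2\ge y|k_*|+\frac\lambda2|k_*|^2+
Y\cdot(k-k_*)+\frac\lambda2|k-k_*|^2.
$$
Define a complex field $V$ by
$\hat V_k=\hat u_k\exp(\ell_*+Y\cdot(k-k_*))$ for $k\in\A$, and
$\hat V_k=0$ otherwise. By the maximality of $k_*$,
\be\label{gauss}
|\hat V_{k_*}|=1,\qquad |\hat V_k|\le\exp(-\lambda|k-k_*|^2/2).
\ee

Let $W$ be the part of $V$ with $|k-k_*|\le w$. Then $\sup|W|\ge1$.
By Lemma \ref{lem_packet} there are an elementary $f=ze_m$ and a
frequency $p'$ such that
$$
|p'-m-2k_*|\le2w,\qquad |g_{p'}(Q_f(W))|\ge cw^{-d}\ge cn^{-66}.
$$
By (\ref{sizes}) and (\ref{gauss}), replacing $W$ by $V$ changes this
coefficient by at most $n^C\exp(-\rho n^2/4)$.

Let $u_\A$ be the part of $u$ with spectrum in $\A$. By (\ref{Qf}),
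$$
g_{p'}(Q_f(u_\A))=\exp\big(-2\ell_*-Y\cdot(p'-m-2k_*)\big)\,
g_{p'}(Q_f(V)).
$$
The modulus of this vector is at least $cn^{-66}\exp(-2\ell_*-4yw)$,
which exceeds $e^{-3L/4}$. On the other hand,
$$
\sum_{j\notin\A}(1+|j|)^2|\hat u_j|\le
e^{-9L/10}\sum_j(1+|j|)^2|\hat u_j|^{1/10}\le Ce^{-9L/10}.
$$
So the modes outside $\A$ are negligible, and
\be\label{Qlarge}
|g_{p'}(Q_f(u))|\ge cn^{-66}\exp(-2\ell_*-4yw).
\ee

Finally we use (\ref{double}). Since $|p'|\ge|k_*|$ is large, the
constant terms have no coefficient at $p'$. The linear terms
contribute at most $C|p'|^3\max_{|p-p'|\le C}|\hat u_p|$, and
$|p'|\le CL$. The operator $[[X_f,X_0],X_0]$ is a combination of words
of length three with bounded coefficients. Hence (\ref{Qlarge})
provides $p$ and a word $I$ of length $0$ or $3$ with
$$
|p-2k_*|\le3w,\qquad \ell\le2\ell_*+4yw+C\log n.
$$
By (\ref{sizes}), $\ell\le3L/4$. By (\ref{kstar}) and (\ref{sizes}),
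$$
y'|p|-\ell\ge2(\bar y|k_*|-\ell_*)-10yw-C\log n\ge7M/4.
$$
Thus (b) holds.
\end{proof}

\begin{lem}\label{lem_start}
For every large integer $r$ and every $u\in\G_\rho$ there are $p$ with
$|p|\ge r/2$ and a word $I$ of length $2r+1$ such that
$|X_Ig_p(u)|\ge C^{-r}$.
\end{lem}

\begin{proof}
We choose non-collinear $m_1,m_2\in\K$ and fields $f$, $\phi_0$ with
the single frequencies $m_1$, $m_2$, respectively. Put
$\phi_{r+1}=b(f,\phi_r)$. Then $\phi_r$ has the single frequency
$p_r=m_2+rm_1$.

If $d=3$, take $a=m_1\times m_2$, $f=(a\times m_1)e_{m_1}$ and
$\phi_0=ae_{m_2}$. By (\ref{b}), $\phi_r=(i|a|^2)^rae_{p_r}$.

If $d=2$, by \textbf{H} (i) we can arrange that $|m_2|>|m_1|$ and
$m_1\cdot m_2>0$. Take $f=m_1^\perp e_{m_1}$ and
$\phi_0=m_2^\perp e_{m_2}$. By (\ref{b}),
$$
b(f,p_r^\perp e_{p_r})=i(m_1^\perp\cdot m_2)\,
\frac{|p_r|^2-|m_1|^2}{|p_{r+1}|^2}\,p_{r+1}^\perp e_{p_{r+1}},
$$
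and the fraction is bounded below by a positive constant.

In both cases $|X_{\phi_r}g_{p_r}|=|g_{p_r}(\phi_r)|\ge C^{-r}$. By
(\ref{bracket}), $X_{\phi_{r+1}}=-[X_{\phi_r},[X_f,X_0]]$. So
$X_{\phi_r}$ is a combination of words of length $2r+1$, and the
moduli of its coefficients sum to at most $C^r$. One of these words
has the required property.
\end{proof}

We now prove the theorem. Denote its parameter by $n_*$, and keep $n$
as a running index. Put
$$
t_{n_*}=0,\qquad t_{n+1}=t_n+\sigma_n,\qquad
T=T_{n_*}=\lim_{n\to\infty}t_n.
$$
Then $T\le3\exp(-n_*^{30})$, and
\be\label{rest}
0\le T-t_{n+1}\le3\exp(-(n+1)^{30})\le h_{n,n^{11}},\qquad n\ge n_*.
\ee
By (\ref{ball}), outside an event of probability at most $e^{-n_*}$,
we have $T<\zeta$ and the solution stays in a fixed ball of $\G_\rho$
up to time $T$. All the preceding statements are used for this ball.
Define
$$
y_{n_*+1}=n_*^{31},\qquad y_{n+1}=y_n(1+2n^{-2}),\qquad
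M_n=M(u(t_n),y_n,n),\qquad n>n_*.
$$
Then $1\le y_n\le n^{31}$ and $y_n\le y_\infty:=2n_*^{31}$.

\emph{The first step.} Apply Proposition \ref{prop_main} with $n=n_*$
to the pair $(p,I)$ from Lemma \ref{lem_start}, where
$r=\lceil n_*^{19/2}\rceil$. Here $A\ge\exp(-Cn_*^{79/2})$. With
probability at least $1-e^{-cn_*}$ we obtain
$$
-\log|\hat u_p(t_{n_*+1})|\le Cn_*^{79/2}\le L_{n_*+1}.
$$
Since $y_{n_*+1}|p|\ge n_*^{81/2}/2$, this gives
$M_{n_*+1}\ge(n_*+1)^{38}$.

\emph{The induction step.} Let $n>n_*$. On the event that $u(t_n)$ is
in the ball and $M_n\ge n^{38}$, choose a pair $(p,I)$ from Lemma
\ref{lem_double} by a fixed rule. Apply Proposition \ref{prop_main} to
it, conditionally on the past up to $t_n$. Outside an event of
probability at most $e^{-cn}$, we get by (\ref{rest})
\be\label{both}
-\log|\hat u_p(t)|\le\ell+Cn^{30}\le L_{n+1}
\qquad\hbox{for }t=t_{n+1}\hbox{ and for }t=T.
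\ee
Therefore $M_{n+1}\ge M_n+n^{38}/5$ in case (a), and
$M_{n+1}\ge3M_n/2$ in case (b). In both cases
$M_{n+1}\ge(n+1)^{38}$. The exceptional probabilities sum to at most
$e^{-cn_*}$, with a smaller $c$. Outside the union of the exceptional
events, (\ref{both}) holds for every $n>n_*$.

\emph{Conclusion.} By definition, $M_n\le Cy_\infty n^{40}$. Since
$M_n\ge n^{38}$ and case (b) multiplies $M_n$ by at least $3/2$, a run
of consecutive steps of type (b) which begins at $n$ has length
$O(\log n)$ as $n\to\infty$. Also $L_{n+O(\log n)}/L_n\to1$. So for
every sufficiently large $K$ there is a step $n$ of type (a) with
$$
4y_\infty K\le L_n\le L_{n+1}\le5y_\infty K.
$$
The frequency $p$ chosen at this step satisfies
$|p|\ge L_n/(4y_\infty)\ge K$. By (\ref{both}),
$$
|\hat u_p(T)|\ge\exp(-5y_\infty K)\ge\exp(-n_*^{32}K).
$$
This proves (\ref{local}).

\section{Proof of Theorem \ref{thm2}}

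We begin with \emph{statement I}. The upper bound in (\ref{main}) is
the Gevrey regularity of \cite{FT}: for every $t\in(0,\zeta)$ there is
$\rho>0$ with $u(t)\in\G_\rho$. Let us recall why it holds for our
force. The estimate $\|b(u,v)\|_{H^{-1/2}}\le C\|u\|_{H^1}\|v\|_{H^1}$
involves only the moduli of the Fourier coefficients, so it persists
under exponential weights. Moreover,
$$
e^{(\sqrt t-\sqrt s)|k|}e^{-\nu(t-s)|k|^2}\le Ce^{-\nu(t-s)|k|^2/2},
\qquad 0\le s\le t.
$$
Hence, on a short interval, the mild equation for $v=u-Z$ is a
contraction in the norm $\sup_s\|e^{\sqrt s|\nabla|}v(s)\|_{H^1}$. The
length of the interval depends only on the $H^1$ norm of the initial
value and on a bound for $|Z|$. It remains to restart the equation
shortly before time $t$.

For the lower bound, let $\mathcal N$ be the Borel set of the fields
for which there is no $C_1$ such that
$\max_{|k|\ge K}|\hat u_k|\ge e^{-C_1K}$ for all large $K$. Fix
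$\rho$, $R$ and $S>0$. Let $\chi(t)$ and $\psi(t)$ be the indicators of
the events
$$
\{t<\zeta,\ \|u(t)\|_\rho\le R\}\qquad\hbox{and}\qquad
\{t<\zeta,\ u(t)\in\mathcal N\},
$$
respectively. Take the variables $T_n$ independent of $u(0)$ and $Z$.
Theorem \ref{thm1}, applied conditionally on the past up to time $t$,
gives $\E\chi(t)\psi(t+T_n)\le e^{-cn}$. Hence
$$
\E\int_0^S\chi(t)\psi(t+T_n)\,\df t\le Se^{-cn}.
$$
Let $n\to\infty$. Then $T_n\to0$, and translations are continuous in
$L_1$. By dominated convergence,
$$
\E\int_0^S\chi(t)\psi(t)\,\df t=0.
$$
Now let $S,R\to\infty$ and $\rho\to0$ along sequences. Since $u(t)$ is
analytic for every $t\in(0,\zeta)$, we conclude that, with probability
one, $u(t)\notin\mathcal N$ for almost every $t\in(0,\zeta)$. This is
the lower bound in (\ref{main}). For such $t$ there are arbitrarily
large $k$ with $|\hat u_k(t)|\ge e^{-C_1|k|}$, so
$\rad(u(t))<\infty$.

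To prove \emph{statement II}, let $\zeta_s$ be the lifetime of the
strong solution issued from $u(s)$ at time $s$. By statement I and
Fubini's theorem, with probability one, for almost every $s$ the bound
(\ref{main}) holds at almost every $t\in(s,s+\zeta_s)$. By Fubini's
theorem again, it holds at almost every $t$ for which the set
$\{s<t:t<s+\zeta_s\}$ has positive measure. Along a fixed path,
$\zeta_s$ is bounded below on $\{s\le S:\|u(s)\|_{H^1}\le R\}$. So
every density point of this set is such a $t$. For integer $S$ and
$R$, these density points cover almost all of $(0,\infty)$.

Finally, we prove Corollary \ref{cor}. The measure $\pi$ is
concentrated on $H^1$. Apply statement I to a stationary solution, and
choose a time at which (\ref{main}) holds with probability one. This
gives the first assertion. It follows that there are non-random $C_2$
and $K_0$ such that the set of fields with
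$\sum_{|k|\ge K}|\hat u_k|^2\ge e^{-C_2K}$ for all $K\ge K_0$ has
$\pi$-measure at least $1/2$. Integration over this set gives the
second assertion.

\end{document}
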